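\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{mtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bd}{\bar\delta}
\newcommand{\DD}{\mathbb D}

\title{Positive Metric Entropy and a Chaotic Sea\\ of Almost Full Measure in Annular Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the billiard between a unit circle and a circular obstacle of radius $r$ whose centers are at a distance $\delta$. For every $0<\delta<1$ and every sufficiently small $r$, we prove that the first return to the obstacle map has a Bernoulli component with nonzero Lyapunov exponents, whose complement has measure at most $r^c$. The entropy of this map is $2\log(1/r)$ up to a bounded error. In particular the billiard has positive metric entropy, which answers a question of Batista, Dias Carneiro and Oliffson Kamphorst. For an open set of parameters this chaotic sea coexists with elliptical islands.
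\end{abstract}

\section{Introduction}

A billiard is the motion of a point which travels with unit speed in a plane region, the {\em table}, and is reflected elastically at its boundary. The map taking each collision to the next one preserves an area. A basic problem is to decide whether the {\em chaotic region}, where the Lyapunov exponent is positive, has positive area.

The answer is affirmative for dispersing tables \cite{sinai}, for tables built on the defocusing mechanism \cite{buni,woj} and for certain lemon tables \cite{lemon,fan}. All these proofs rest on an invariant cone field. So does the proof for mushrooms \cite{mush}, where islands are present but are separated from the chaotic region by explicit curves. When islands are created by homoclinic tangencies in the middle of the hyperbolic dynamics, no such cone field is available.

Here we consider annular tables. The {\em exterior boundary} is the unit circle centered at the origin, and the {\em obstacle} is a disc of radius $r$ centered at $(\delta,0)$, with $\delta+r<1$. We denote by $M$ the cylinder of collisions with the obstacle, by $\mu$ its normalized area, by $G=G_{\delta,r}$ the first return map to $M$ and by $\lambda(x)\ge0$ the Lyapunov exponent of $G$. Chords at a distance larger than $\delta+r$ from the origin never lead to the obstacle. They form the {\em whispering gallery}, where the motion is integrable.

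These tables were introduced by Sait\^o et al.\ \cite{saito}, whose experiments suggested that the motion outside the whispering gallery becomes ergodic as $(\delta,r)\to(1,0)$. For generic convex tables with a small obstacle, positive topological entropy was obtained in \cite{foltin,chen}. Dettmann and Fain \cite{dettmann} found stable periodic orbits in annular tables with arbitrarily small obstacles. Batista, Dias Carneiro and Oliffson Kamphorst \cite{bdk} constructed horseshoes which become dense in $M$ as $(\delta,r)\to(1,0)$. For many parameters they also found homoclinic tangencies, and elliptical islands which become dense as well. Their horseshoes have zero measure. They asked whether the chaotic region has positive measure for any value of the parameters, and how large the region occupied by the islands is.

Our first result shows that the chaotic region occupies almost all of $M$, for every eccentricity and every small obstacle. No parameter is excluded.

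\begin{mtheorem}\label{thmA}
There are absolute constants $B,C,c>0$ such that, for all parameters in
$$\Omega_B=\{(\delta,r):\ 0<\delta<1,\ \ 0<r\le(\delta-\delta^2)^B\},$$
we have
$$\mu\Big\{\lambda\ge\log\frac1r\Big\}\ge1-r^c\qquad\text{and}\qquad\Big|h_\mu(G)-2\log\frac1r\Big|\le C\log\frac1{\delta-\delta^2}.$$
In particular the billiard has positive metric entropy.
\end{mtheorem}

So the islands have total measure at most $r^c$. They forbid ergodicity in general, but the observation of \cite{saito} is correct in the following asymptotic sense.

\begin{mtheorem}\label{thmB}
The constants $B$ and $c$ can be chosen so that, for $(\delta,r)\in\Omega_B$, there is an invariant set $\mathcal C\subset M$ with $\mu(\mathcal C)\ge1-r^c$ on which $\lambda>0$ and $G$ is Bernoulli. The trajectories through $\mathcal C$ fill the complement of the whispering gallery, except for a proportion at most $r^c$ of its area.
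\end{mtheorem}

Combining this with the islands of \cite{bdk}, we obtain the mixed phase space seen in the experiments.

\begin{mtheorem}\label{thmC}
There is an open subset of $\Omega_B$, whose closure contains the segment $[1/\sqrt2,1]\times\{0\}$, on which the Bernoulli component $\mathcal C$ coexists with elliptical islands. For these parameters $0<\mu\{\lambda=0\}\le r^c$.
\end{mtheorem}

A typical return to the obstacle expands by a factor of about $r^{-2}$. The difficulty is that a rare passage near a fold may turn the expanded direction into a contracted one, and undo an arbitrarily long period of growth. For the standard map with a large parameter, this difficulty was recently overcome in a preprint of OpenAI \cite{openai}. Slijep\v cevi\'c \cite{slij} made that argument effective and found the entropy up to a bounded error. Our plan comes from these two works. We take from them the use of the shortfall from maximal growth, the exclusion of cancellations at matched scales of the past and the future, the near independence of the two ends of a stretch of fast growth, and the final bootstrap with a doubling inequality. Their theorems concern one explicit smooth map, and we do not use any of them.

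Three things have to be done differently. First, $G$ has infinitely many discontinuities and an unbounded derivative, and its stable curves are cut short. We replace the global product structure of the standard map by a growth lemma and a covering argument. Second, cancellations must be excluded for a geometric reason. Each reflection at the obstacle adds an arc $\sqrt{1-b^2}$ to the slope of the stable direction, where $b$ is the impact parameter. The fourth derivative of this function has a fixed sign, so the contributions of the past and of the future cannot compensate each other. Third, we pass from one time scale to the next by a direct stopping time argument. It bounds the exceptional set by a negative power of the expansion rate, whereas the bound in \cite{slij} is logarithmic. It also provides the long invariant curves needed for Theorem~\ref{thmB}.

Some questions remain open. We prove nothing about large obstacles. We also do not know whether the small set $M\setminus\mathcal C$ consists only of islands.

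The paper is organized as follows. Section~\ref{sec:prel} describes one return to the obstacle, and Section~\ref{sec:regular} the derivative along long orbits. Sections~\ref{sec:tang} and~\ref{sec:tubes} contain the two main estimates. They are combined in Section~\ref{sec:measure} to prove Theorem~\ref{thmA}. Theorems~\ref{thmB} and~\ref{thmC} are proved in Section~\ref{sec:erg}.

\section{Preliminaries}\label{sec:prel}

Throughout, $\bd=\delta-\delta^2\le1/4$, $r\le\bd^B$ and
$$L=r^{-2}.$$
The letters $C,c$ denote positive absolute constants. A number is {\em moderate} if it lies between $\bd^{C}$ and $\bd^{-C}$. We write $X\lesssim Y$ if $X\le KY$ with $K$ moderate, $X\asymp Y$ if $X\lesssim Y\lesssim X$, and $o(1)$ for a quantity of modulus at most $r^c$. The exponent $B$ is chosen last. We impose finitely many smallness conditions on $r$, each of the form $Kr^c\le1$ with $K$ moderate, so they all hold if $B$ is large. For a fixed $\delta$, ``moderate'' may be read as ``independent of $r$''.

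A collision at $(\delta,0)+r(\cos\omega,\sin\omega)$, with angle $\beta$ from the normal to the outgoing velocity, is represented by $x=(\omega,b)$, where $b=\sin\beta$. Thus $M=\mathbb S^1\times(-1,1)$, $d\mu=d\omega\,db/4\pi$ and $\det DG=1$. Norms and distances refer to these coordinates. The isometry $\mathcal I(\omega,b)=(\omega,-b)$ satisfies $\mathcal IG\mathcal I=G^{-1}$. The outgoing direction, the incoming direction and the outgoing angular momentum about the origin are
$$\varphi=\omega+\beta,\qquad\psi=\omega+\pi-\beta,\qquad p=\delta\sin\varphi+rb.$$
A reflection at the exterior boundary preserves $p$ and turns the direction by $\Theta(p)=2\arccos p$. After $j$ such reflections, the direction and the impact parameter are
\begin{equation}\label{eq:flight}
\psi^{(j)}=\varphi+j\Theta(p),\qquad b^{(j)}=\frac{p-\delta\sin\psi^{(j)}}r .
\end{equation}
Let $m=m(x)$ be the least $j\ge1$ with $|b^{(j)}|\le1$. Marking values at $Gx$ by a prime, we have $\psi'=\psi^{(m)}$ and $b'=b^{(m)}$. For a fixed $m$ these formulas define a {\em branch} $G_m$, holomorphic on the set $\mathcal U_m\subset\mathbb C^2$ where $|b|,|p|,|b^{(m)}|<1$. When we use branches, angles are lifted to $\mathbb R$ or $\mathbb C$.

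\begin{definition}
The {\em margin} of the flight from $x$ to $Gx$ is
$$\chi(x)=\min\Big\{\bd,\ |\cos\varphi|,\ |\cos\psi'|,\ 1-|b|,\ 1-|b'|,\ rm,\ \frac1{rm},\ \min_{0<j<m}|b^{(j)}|-1\Big\}.$$
\end{definition}

The margin does not change when the flight is reversed, and moderate numbers are at most $\chi^{-C}$. The vector $u=((1-b^2)^{-1/2},1)$ spans $\ker d\psi$ and satisfies $d\varphi(u)\ge\max(2,|u|)$. At both ends of the flight, $\|d\varphi\|=|u|\le\chi^{-1}$.

\begin{lemma}\label{lem:flight}
There is an absolute $A\ge10$ such that, if $\chi=\chi(x)>0$ and $m=m(x)$, the following hold.
\begin{enumerate}
\item[(a)] $DG(x)v=\Lambda\,d\varphi(v)\,u'+Ev$, where $\chi^AL\le|\Lambda|\le\chi^{-A}L$ and $\|E\|\le\chi^{-A}L^{1/2}$. Also $\|DG(x)\|\le\chi^{-A}L$.
\item[(b)] The points $y\in\mathcal U_m$ with $d:=|y-x|+|G_my-G_mx|\le\chi^A$ form a compact set, on which
$$\|DG_m(y)-DG(x)\|\le\chi^{-A}Ld,\qquad|\Lambda(y)-\Lambda(x)|\le\chi^{-A}L^{1/2}.$$
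If such a $y$ is real, then $m(y)=m$ and $\chi/2\le\chi(y)\le2\chi$.
\item[(c)] The set in (b) contains every $y$ with $|y-x|\le\chi^{3A}/L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\nu=m\Theta'(p)$, $z_0=\delta\cos\varphi$ and $z_1=\delta\cos\psi'$. From \eqref{eq:flight},
\begin{equation}\label{eq:DG}
d\psi'=(1+\nu z_0)\,d\varphi+r\nu\,db,\qquad db'=\frac{z_0-z_1-\nu z_0z_1}{r}\,d\varphi+(1-\nu z_1)\,db,
\end{equation}
and $d\omega'=d\psi'+db'/\sqrt{1-b'^2}$. Since $\chi\le|r\nu|\lesssim\chi^{-1}$, (a) holds with $\Lambda=-\nu z_0z_1/r$.

For (b), let $\Delta$ denote increments from $x$ to $y$. The moduli of $b,p,b'$ stay away from $1$, which gives compactness, and $|\Delta\varphi|,|\Delta\psi'|\le\chi^{-C}d$. We have $m\,\Delta\Theta=\Delta\psi'-\Delta\varphi$, $p=\cos(\Theta/2)$ and $1/m\le r/\chi$. Hence $|\Delta p|\le r\chi^{-C}d$. Now $p=\delta\sin\varphi+rb=\delta\sin\psi'+rb'$, and both cosines have modulus at least $\chi$ at $x$. So in fact
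$$|\Delta\varphi|,\ |\Delta\psi'|\le r\chi^{-C}d.$$
This gives the bound on $\Delta\Lambda$. For $0<j<m$, $\psi^{(j)}$ is a convex combination of $\varphi$ and $\psi'$, so $|\Delta b^{(j)}|\le\chi^{-C}d$. The statement on real $y$ follows. The entries of $L^{-1}DG_m$ are fixed polynomials in $r$, $r\nu$, $z_0$, $z_1$, $(1-b^2)^{-1/2}$ and $(1-b'^2)^{-1/2}$. Each of these is at most $\chi^{-C}$ in modulus and changes by at most $\chi^{-C}d$. This proves (b). Item (c) follows from (a) and (b) by continuity along the segment from $x$ to $y$.
\end{proof}

We next count the returns along a curve. Dots denote derivatives along the curve.

\begin{lemma}\label{lem:count}
Let $b=b(\varphi)$ be a $1$-Lipschitz graph over an interval $J$ on which $\zeta\le|\cos\varphi|\le2\zeta$, with $\zeta,|J|\ge r^{1/90}$. Put $j_0=r^{-1/10}$.
\begin{enumerate}
\item[(a)] The set where $|b^{(j)}|\le2$ for some $1\le j\le j_0$ lies in a union $J_0$ of $\lesssim r^{-1/5}$ intervals, of total length $\lesssim r^{3/20}$.
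\item[(b)] For $j>j_0$, the set $\{|b^{(j)}|\le2\}$ consists of $\lesssim j\zeta|J|$ intervals. On each of them $b^{(j)}$ is monotone and
$$|\dot b^{(j)}|\asymp j\zeta^2/r,\qquad|\dot\psi^{(j)}|\asymp j\zeta,\qquad|\cos\psi^{(j)}|\asymp\zeta.$$
In particular $|\{b^{(j)}\in I\}|\lesssim|I|\,|J|\,r/\zeta$ for every interval $I\subset[-2,2]$.
\item[(c)] For $K\ge1$ we have $|\{m>K\zeta/r\}|\lesssim|J|/K$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $|b^{(j)}|\le2$ then $|\sin\psi^{(j)}-\sin\varphi|\le3r/\delta$. So $\psi^{(j)}$ is at a distance $\lesssim r/\zeta$ from $\varphi$ or from $\pi-\varphi$, modulo $2\pi$.

For $j\le j_0$ this means that one of the two functions $j\Theta(\delta\sin\varphi)+2e\varphi$, $e\in\{0,1\}$, is at a distance $\lesssim r^{9/10}$ from $\pi\mathbb Z$. Its derivative is $2e-2jZ(\cos\varphi)$, where $Z(t)=\delta t/\sqrt{1-\delta^2+\delta^2t^2}$ satisfies $|Z|\le1$ and $Z'\ge\bd$. The derivative has modulus at least $r^{1/2}$ outside two arcs of length $\lesssim r^{1/4}$. Outside those arcs the condition defines at most $Cj$ intervals of length $\lesssim r^{2/5}$. Summing over $j$ gives (a).

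On $J$, $\dot p$ has a constant sign and $|\dot p|\asymp\zeta$. For $j>j_0$ we have $j\zeta|J|\ge r^{-1/20}$, so $\psi^{(j)}$ is monotone with $|\dot\psi^{(j)}|\asymp j\zeta$. There are $\lesssim j\zeta|J|$ maximal intervals where $|\cos\psi^{(j)}|\ge\zeta/2$. On each of them the second term dominates in $r\dot b^{(j)}=\dot p-\delta\cos\psi^{(j)}\,\dot\psi^{(j)}$. This gives (b).

For (c), suppose that $\Theta,2\Theta,\dots,N\Theta$ all miss an arc of length $\ell$. Then
\begin{equation}\label{eq:dirichlet}
\Big|\frac\Theta{2\pi}-\frac aq\Big|\le\frac1{qN}\quad\text{for some fraction with }q\le\frac{6\pi}\ell .
\end{equation}
Indeed, Dirichlet's theorem gives a reduced fraction with $q\le N$ satisfying the first inequality. The first $q$ multiples of $\Theta$ are then within $2\pi/q$ of the vertices of a regular $q$-gon. In our case $N=\lfloor K\zeta/r\rfloor$, and $\{\psi:|p-\delta\sin\psi|\le r\}$ contains an arc of length $\gtrsim r/\zeta$. As $\Theta$ is monotone on $J$ with $|\dot\Theta|\asymp\zeta$, the set in (c) has length
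$$\lesssim\frac1\zeta\sum_{q\lesssim\zeta/r}\frac{q\zeta|J|+1}{qN}\lesssim\frac{|J|}K.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:tail}
For all $s>0$ we have $\mu\{\chi<s\}\lesssim s^{1/90}$.
\end{lemma}

\begin{proof}
We may assume $s\le\bd$. By invariance, each of $|\cos\varphi|$, $|\cos\psi'|$, $1-|b|$, $1-|b'|$ is less than $s$ on a set of measure at most $Cs$. Different pairs $(x,j)$ with $0<j<m(x)$ give different chords $(\psi^{(j)},p)$, and this correspondence multiplies area by $r$. Hence $\int rm\,d\mu\le2$, and the last term in the definition of $\chi$ is less than $s$ with probability at most $s$.

Finally, $rm<s$ is possible only if $s>r$. Discard a neighborhood of $\{\cos\varphi=0\}$ of measure $Cs^{1/90}$, and divide the rest of each circle $b=\mathrm{const}$ into intervals as in Lemma~\ref{lem:count}, with $\zeta\ge s^{1/90}$. By (a) and (b), the set $\{m<s/r\}$ has relative length $\lesssim r^{1/10}+s/\zeta$ in each of them.
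\end{proof}

\begin{definition}
An {\em unstable curve} is a Lipschitz graph $\omega=\omega(\beta)$ with $0\le d\omega/d\beta\le2$. Lengths on it are measured by $d\varphi$. It is {\em long} if its length is at least $r^{1/100}$. It is {\em full} if $b$ runs over $(-1,1)$ and $\psi$ is constant on it up to $o(1)$.
\end{definition}

On an unstable curve $1\le d\varphi/d\beta\le3$, so it is also a $1$-Lipschitz graph $b=b(\varphi)$.

\begin{lemma}\label{lem:growth}
For every moderate $\kappa<1$ there is a moderate $\sigma$ such that every long unstable curve $\gamma$ has the following properties.
\begin{enumerate}
\item[(a)] It contains disjoint arcs, of total length at least $(1-\kappa)|\gamma|$, on which $\chi\ge\sigma|\gamma|^2$. Each arc is mapped by $G$ onto an unstable curve of length at least $\sigma$, with distortion bounded by a moderate number independent of $\kappa$.
\item[(b)] It contains an arc which is mapped by $G$ onto a full unstable curve.
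\end{enumerate}
\end{lemma}

\begin{proof}
Discard the points where $|\cos\varphi|$ or $\cos\beta$ is less than $\kappa|\gamma|/100$, and cut the rest into intervals $J$ of length $\kappa|\gamma|/100$. We lose less than $\kappa|\gamma|/2$, and Lemma~\ref{lem:count} applies to each $J$. An arc on which $m$ is constant and larger than $j_0$ has $|d\psi'/db'|\asymp r/\zeta$. So its image is an unstable curve on which $\psi$ is constant up to $o(1)$.

(a) Let $K$ be a large moderate number and $N=K\zeta/r$. Remove from $J$ the set $J_0$ and the points where some $b^{(j)}$, $j_0<j\le N$, is within $K^{-2}$ of $\pm1$. There remain $\lesssim N^2\zeta|J|$ intervals, and on each of them either $m>N$ or $m$ is constant. Keep those with $\zeta/(Kr)\le m\le N$. Cut them into arcs of length $K^{-4}r^2\zeta^{-3}$ and drop the remainders. By Lemma~\ref{lem:count} the total loss is $\lesssim|J|/K$, with a constant independent of $K$. We choose $K$ to make it less than $\kappa|J|/2$.

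The bound on $\chi$ holds by construction. On each arc the variation of $b'$ is $\gtrsim K^{-5}$ and $\lesssim K^{-3}$, while $1-|b'|\ge K^{-2}$. Since $|\dot\varphi'|\asymp m\zeta^2/(r\sqrt{1-b'^2})$, the bounds on length and distortion follow.

(b) Take a point of some $J$ with $m\le N$, at a distance larger than $r^{1/2}$ from $J_0\cup\partial J$. Consider the component of $\{|b^{(m)}|\le1\}$ containing it. If this component contains a point with a smaller value of $m$, move to that point and repeat. The total displacement is $\lesssim r\zeta^{-2}\sum_{j\le N}1/j<r^{2/3}$, so we never meet $J_0\cup\partial J$. The process ends with an arc on which $m$ is constant and $b'$ runs from $-1$ to $1$.
\end{proof}

We shall use the following form of Pesin theory \cite{ks}; see also \cite{ch,ow} for the Bernoulli property. Consider a smooth injective area preserving map, defined off a closed subset $\mathcal Z$ of a compact surface. Assume that the $\epsilon$-neighborhood of $\mathcal Z$ has area at most a constant times a positive power of $\epsilon$. Assume also that the first two derivatives are bounded by a constant times a negative power of the distance to $\mathcal Z$. Then:
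\begin{enumerate}
\item[(P1)] The entropy is $\int\lambda\,d\mu$.
\item[(P2)] Almost every point with $\lambda>0$ has stable and unstable manifolds, and these laminations are absolutely continuous.
\item[(P3)] If all powers of the map are ergodic on an invariant set of positive area where $\lambda>0$, then the map is Bernoulli on that set.
\end{enumerate}
The hypotheses hold for $G$ with $\mathcal Z=\overline M\setminus\{\chi>0\}$, and by reversibility for $G^{-1}$. In checking this, constants may depend on $\delta$ and $r$. The first follows from Lemmas~\ref{lem:flight}(c) and~\ref{lem:tail}. For the second, the derivatives are bounded by powers of $m$, $(1-|b|)^{-1}$ and $(1-|b'|)^{-1}$. Use the coordinates $(\varphi,b)$, which are H\"older equivalent to $(\omega,b)$, and take a ball of radius $d$ about $x$ which avoids $\mathcal Z$. On it $m$ is constant and $\cos\psi'\ne0$, so \eqref{eq:DG} gives $2rmd\le\pi$. By \eqref{eq:DG} again, its image in the coordinates $(\psi',b')$ contains a ball about $Gx$ of radius $\mathrm{const}\cdot d/m$. Hence $1-|b'|\ge\mathrm{const}\cdot d^2$.

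\section{Measuring the loss of hyperbolicity: Regular Times}\label{sec:regular}

In this section we compare the growth of the derivative with the typical rate $L$. Write $x_k=G^kx$ and
$$w=2A\log_L(1/\chi),\qquad w_k=w(x_k),\qquad\Pi_{ij}=DG^{j-i}(x_i),\qquad g(i,j)=\log_L\|\Pi_{ij}\|.$$
As the determinants are $1$, $g$ is symmetric, nonnegative and satisfies the triangle inequality. By Lemma~\ref{lem:flight}(a), $g(k,k+1)\le1+w_k/2$.

For an interval of integers $J=[i,j]$ let $|J|=j-i$ and $W(J)=\sum_{i\le k<j}w_k$. The {\em defect} of $J$ is
$$D(J)=D[i,j]=|J|+W(J)-g(i,j).$$
We set $D=\infty$ if $J$ contains a flight of margin zero. The defect is superadditive and $D\ge W/2$, so it increases with $J$. Moreover $|g(i,j)-|J||\le D(J)$, and for adjacent intervals
\begin{equation}\label{eq:extend}
D(J\cup J')\le D(J)+2|J'|+\tfrac32W(J').
\end{equation}
By reversibility, every statement about the future has a counterpart for the past.

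We fix a small absolute constant $\eta>0$. The constants $C$ in expressions $C\eta$ and $C\rho_k$ below do not depend on $\eta$, and we assume $C\eta\le10^{-3}$ for all of them. Moderate factors are absorbed in $L^\eta$.

\begin{definition}
For a finite interval $I$ and $k\in I$, let
$$\rho_k=\eta+\max\{D(J)-\eta|J|:\ k\in J\subset I\}\ge\eta.$$
The time $k$ is {\em regular in $I$} if $\rho_k=\eta$.
\end{definition}

Clearly $|\rho_{k+1}-\rho_k|\le\eta$ and $w_k/2\le D[k,k+1]\le\min(\rho_k,\rho_{k+1})$. A minimal cover of the irregular times by intervals with $D(J)>\eta|J|$ splits into two disjoint families. This gives the usual Pliss bound
\begin{equation}\label{eq:pliss}
\#\{\text{irregular times in }I\}\le4D(I)/\eta .
\end{equation}

Let $e(\Pi)$ be a most contracted unit vector of $\Pi\in SL(2,\mathbb R)$. For a unit vector $v$,
\begin{equation}\label{eq:svd}
\|\Pi\|\,|v\wedge e(\Pi)|\le|\Pi v|\le\|\Pi\|\,|v\wedge e(\Pi)|+\|\Pi\|^{-1}.
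\end{equation}
Given a base time $k$, put $e_i=e(\Pi_{ki})$ and $\Gamma(i,j)=g(i,k)+g(k,j)-g(i,j)$. Applying $\Pi_{ij}=\Pi_{kj}\Pi_{ki}^{-1}$ to the orthogonal vectors $\Pi_{ki}e_i$ and $\Pi_{ki}e_i^\perp$ gives
\begin{equation}\label{eq:angle}
|e_i\wedge e_j|\le L^{-\Gamma(i,j)}\le|e_i\wedge e_j|+L^{-2g(k,i)}+L^{-2g(k,j)} .
\end{equation}
In particular the contracted directions converge, as in \cite{bc}:
\begin{equation}\label{eq:converge}
|e_l\wedge e_{l+1}|\le L^{-2(l-k)+2D[k,l+1]}\qquad(l>k).
\end{equation}
For $i\le k\le j$ we also have $\Gamma(i,j)=D[i,j]-D[i,k]-D[k,j]$.

\begin{lemma}\label{lem:add}
If $i\le k\le j$ lie in $I$, then $D[i,j]\le D[i,k]+D[k,j]+C\rho_k$.
\end{lemma}

\begin{proof}
Let $\rho=\rho_k$ and $n=\lceil4\rho\rceil$. If $j-k<n$, then $\Gamma(i,j)\le2g(k,j)\le C\rho$. The case $k-i<n$ is similar. Otherwise $\Gamma(k-n,k+n)\le2\eta n+\rho$, and \eqref{eq:angle} and \eqref{eq:converge} give
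$$|e_i\wedge e_j|\ge L^{-2\eta n-\rho}-6L^{-2(1-\eta)n+2\rho}\ge\tfrac12L^{-2\eta n-\rho},$$
because $(2-4\eta)n-3\rho\ge1$. Since $\eta n\le2\rho$, the lemma follows from \eqref{eq:angle}.
\end{proof}

Consequently, for $l\le i\le j$ in $I$,
\begin{equation}\label{eq:rate}
|g(l,j)-g(l,i)-(j-i)|\le C\eta(j-i)+C\min(\rho_i,\rho_j).
\end{equation}

\begin{lemma}\label{lem:carried}
If all flights in $I$ have $w\le1/4$, then $D(I)\le2W(I)$. In general,
$$D(I)\le2W(I)+4\,\#\{\text{irregular times in }I\}.$$
\end{lemma}

\begin{proof}
Let $w\le1/4$ and $|v|\le2|d\varphi(v)|$. By Lemma~\ref{lem:flight}(a), $DGv=\Lambda\,d\varphi(v)(u'+e)$ with $|e|\le2L^{-1/4}$. So this cone is preserved, and $|d\varphi(v)|$ is multiplied by at least $|\Lambda|\ge L^{1-w/2}$. Starting from $v=\partial_\omega$, and using $\|d\varphi\|\le\chi^{-1}$ at the end, we get $g\ge|I|-W(I)$. This is the first claim.

In general, cut $I$ at the regular times which are adjacent to an irregular one. There are at most two cuts for each irregular time, and each cut costs at most $1$ by Lemma~\ref{lem:add}. The first claim applies to the pieces made of regular times. A piece $J$ with $q\ge1$ irregular times has $D(J)\le W(J)+|J|\le W(J)+2q$.
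\end{proof}

\begin{lemma}\label{lem:perturb}
There is an absolute $C_1$ with the following property. Let $[i,j]\subset I$, and let $y_i,\dots,y_j\in\mathbb C^2$ satisfy $y_{k+1}=G_{m(x_k)}y_k$ and
$$\theta:=\sum_{k=i}^jL^{C_1\rho_k}|y_k-x_k|\le1.$$
Then Lemma~\ref{lem:flight}(b) applies at each step, and the derivatives $\widetilde\Pi_{il}$ along $(y_k)$ satisfy $\|\widetilde\Pi_{il}-\Pi_{il}\|\le\theta\|\Pi_{il}\|$ for $i\le l\le j$.
\end{lemma}

\begin{proof}
The first claim holds because $\chi(x_k)^A=L^{-w_k/2}$. So the difference $E_k$ between the derivatives at $y_k$ and $x_k$ has norm at most $L^{1+\rho_k}(|y_k-x_k|+|y_{k+1}-x_{k+1}|)$. We have
$$\widetilde\Pi_{il}-\Pi_{il}=\sum_{i\le k<l}\Pi_{k+1,l}\,E_k\,\widetilde\Pi_{ik}.$$
By induction on $l$, $\|\widetilde\Pi_{ik}\|\le2\|\Pi_{ik}\|$. By Lemma~\ref{lem:add}, applied at $k$ and $k+1$, we have $\|\Pi_{k+1,l}\|\,L\,\|\Pi_{ik}\|\le L^{C\rho_k}\|\Pi_{il}\|$. Since $\rho_k\le2\rho_{k+1}$, the estimate follows.
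\end{proof}

\section{Scarcity of Tangencies}\label{sec:tang}

If two stretches of small defect join into one of large defect, the contracted directions of the past and of the future are almost tangent at the junction. We show that this is exponentially rare. Given $\alpha>0$, let
$$\mathcal B_n=\{x:\ D[0,n]>\eta n,\text{ and }D[0,k],\,D[k,n]\le10\alpha n\text{ for some }k\in[0,n]\}.$$

\begin{theorem}\label{thm:tang}
There are absolute constants $0<\alpha<\eta/200$, $c>0$ and $n_0$ such that $\mu(\mathcal B_n)\le L^{-cn}$ for $n\ge n_0$.
\end{theorem}

Let $\varepsilon>0$ be an absolute constant, much smaller than $\eta$, and let $n$ be large in terms of $\varepsilon$. With base time $0$, put
$$\mathcal X_n=\{x:\ D[-n,0],\,D[0,n]\le\varepsilon n,\quad|e_{-n}\wedge e_n|\le L^{-n}\}.$$
At each point of $\mathcal X_n$, one of the vectors $v\in\{\partial_\omega,\partial_b\}$ has $|v\wedge e_{\pm n}|\ge1/2$. Fix $v$ and a line parallel to it, and let $X$ be the set of such points on this line. Choose positively oriented orthonormal coordinates $(t,s)$ in which the line is $s=0$ and $v=\partial_t$. We identify a point of the line with its coordinate $t$, and dots denote $\partial_t$. Our aim is to bound the length of $X$.

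Fix $x\in X$. Take $\rho_i$ and regular times relative to $[0,n]$, and put $a_i=\|\Pi_{0i}\|$. From $|\Pi_{0n}v|\ge a_n/2$ and Lemma~\ref{lem:add},
\begin{equation}\label{eq:transv}
|\Pi_{0i}v|\ge\frac{a_n}{2\|\Pi_{in}\|}\ge L^{-C\rho_i}a_i .
\end{equation}
Let $y_l(t)$ be the orbit of the complex point $t$ under the branches of $x$. For a large absolute $C_2$, consider the disc
$$\DD_i=\{t\in\mathbb C:\ |t-x|<L^{-C_2\rho_i}/a_i\}.$$
Move $t$ along a radius. As long as the sum $\theta$ of Lemma~\ref{lem:perturb} for $[0,i]$ is at most $1$, we have $|y_l-x_l|\le2a_l|t-x|$. Then \eqref{eq:rate} gives $\theta\le L^{C\rho_i}a_i|t-x|$. Hence $y_0,\dots,y_i$ are holomorphic on all of $\DD_i$, and there
\begin{equation}\label{eq:disc}
|y_l-x_l|\le\theta,\qquad|\dot y_l-\Pi_{0l}v|\le\theta a_l\quad(l\le i),\qquad\theta\le L^{(C-C_2)\rho_i},
\end{equation}
with $C$ independent of $C_2$. Real points of $\DD_i$ follow the branches of $x$ up to time $i$.

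We write $O^*(Y)$ for a quantity of modulus at most $L^{C\eta}Y$, and $Y'\approx Y$ if $L^{-C\eta}\le|Y'|/Y\le L^{C\eta}$. For a function $f$ on $M$ we write $f_i=f(y_i)$.

Call $i$ {\em nearly regular} if $|i-j|\le2$ for some regular $j\in[10,n-10]$. At such a time $a_i\approx La_{i-1}$, and the two adjacent flights have margins $\approx1$. By Lemma~\ref{lem:flight}(a), $\Pi_{0i}v$ is a multiple of $u$ up to $O^*(ra_i)$. Note that $dp(u)=2\delta\cos\varphi/\sqrt{1-b^2}+r$. If $C_2$ is large, \eqref{eq:transv} and \eqref{eq:disc} therefore give
\begin{equation}\label{eq:near}
\dot b_i,\ \dot\varphi_i,\ \dot p_i\approx a_i,\qquad\cos\varphi_i,\ 1-|b_i|,\ 1-|p_i|\approx1\qquad\text{on }\DD_i .
\end{equation}

We approximate the stable direction by level curves. For a function $f$ of $(t,s)$, let $\Sigma[f]=\partial_sf/\partial_tf$ on the line $s=0$. Then
\begin{equation}\label{eq:bracket}
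\Sigma[f]-\Sigma[h]=\frac{\{h,f\}}{\dot f\,\dot h},
\end{equation}
where the Poisson bracket $\{h,f\}=h_\omega f_b-h_bf_\omega$ is preserved by all branches. Let $\xi_i=p_i$ if $i$ is nearly regular. Otherwise let $\xi_i$ be the one of $\omega_i,b_i$ with the larger $t$-derivative at $x$, in modulus. Regarding $\xi_i$ as a function of the initial point, put $\Sigma_i=\Sigma[\xi_i]$. Thus $\Sigma_0=0$.

On $\DD_i$ we have $|\dot\xi_l|\ge L^{-C\rho_i}a_l$ for $l=i-1,i$, and $|\{\xi_{i-1},\xi_i\}|\le L^{1+C\rho_i}$. By \eqref{eq:bracket} and Cauchy's estimates, on the disc $\frac12\DD_i$ of half the radius,
\begin{equation}\label{eq:crude}
|\partial_t^q(\Sigma_i-\Sigma_{i-1})|\le L^{2+C\rho_i}a_i^{\,q-2},\qquad0\le q\le4.
\end{equation}
The shape of the obstacle enters in the next lemma.

\begin{lemma}\label{lem:fourth}
If $j\in[10,n-10]$ is regular, then
$$\partial_t^4\Sigma_j\ge L^{-C\eta}a_j^2\ \text{ on }\tfrac12\DD_j\cap\mathbb R,\qquad\text{and}\qquad\dot\Sigma_n(x)-\dot\Sigma_j(x)=O^*(L^{-1}/a_j).$$
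\end{lemma}

\begin{proof}
Let $j-1\le i\le j+2$, so that $i-1$ and $i$ are nearly regular. We pass from $p_i$ to $p_{i-1}=\delta\sin\psi_i+rb_i$ through $b_i$ and $\psi_i$. By \eqref{eq:bracket},
\begin{equation}\label{eq:three}
\Sigma_i-\Sigma_{i-1}=-\frac{\delta\cos\varphi_i}{\dot p_i\,\dot b_i}+\frac1{\dot b_i\,\dot\psi_i}-\frac r{\dot\psi_i\,\dot p_{i-1}} .
\end{equation}
The last two terms are larger than the first, but they extend to much larger discs.

Indeed, $\psi_i=\varphi_{i-1}+m\Theta(p_{i-1})$ with $m\approx1/r$. So $\psi_i$ is holomorphic on $\DD_{i-1}$, whose radius is $\approx r^{-2}/a_i$, and there $\dot\psi_i\approx ra_i$ by \eqref{eq:near}. On this disc the third term is $O^*(r^{-2}a_i^{-2})$. On a concentric disc of suitable radius $\approx r^{-1}/a_i$ we have $\cos\psi_i\approx1$. There $b_i=(p_{i-1}-\delta\sin\psi_i)/r$ satisfies $\dot b_i\approx a_i$, and the second term is $O^*(r^{-1}a_i^{-2})$. So for $1\le q\le4$ the $q$-th derivatives of these two terms on $\DD_i$ are $O^*(r^{q-1}a_i^{q-2})$.

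Cauchy's estimate on the intermediate disc also gives $\dot b_i=\dot b_i(x)(1+O^*(r))$ on $\DD_i$. Thus $b_i=\hat b+O^*(r)$ there, where $\hat b(t)=b_i(x)+\dot b_i(x)(t-x)$. Since
$$\dot p_i=\delta\cos\varphi_i\Big(\dot\psi_i+\frac{2\dot b_i}{\sqrt{1-b_i^2}}\Big)+r\dot b_i,$$
the first term of \eqref{eq:three} equals
$$-\frac{\sqrt{1-\hat b^2}}{2\,\dot b_i(x)^2}+O^*(ra_i^{-2})\qquad\text{on }\DD_i .$$
We conclude that $\partial_t^q(\Sigma_i-\Sigma_{i-1})=O^*(a_i^{q-2})$ on $\frac12\DD_i$ for $1\le q\le4$, and that
\begin{equation}\label{eq:sign}
\partial_t^4(\Sigma_i-\Sigma_{i-1})=\frac{3\,(1+4\hat b^2)}{2\,(1-\hat b^2)^{7/2}}\;\dot b_i(x)^2+O^*(ra_i^2).
\end{equation}

Now sum over $i$, using \eqref{eq:rate} and $\rho_i\le\eta(1+|i-j|)$. For $i<j$ we have $\DD_j\subset\DD_i$. In $\partial_t^4\Sigma_j$ the term $i=j$ is at least $\dot b_j(x)^2$ by \eqref{eq:sign}. The term $i=j-1$ is $O^*(L^{-2}a_j^2)$, and so is the sum over $i\le j-2$, by \eqref{eq:crude}. In $\dot\Sigma_n(x)-\dot\Sigma_j(x)$ the terms $i=j+1,j+2$ are $O^*(L^{-1}/a_j)$, and so is the sum over $i\ge j+3$, again by \eqref{eq:crude}.
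\end{proof}

The same construction for the past gives numbers $a_i^-$, discs $\DD_i^-$ and functions $\Sigma_i^-$. The reflection $\mathcal I$ reverses orientation, and so it changes the sign in \eqref{eq:bracket}. Hence Lemma~\ref{lem:fourth} holds for the past with
\begin{equation}\label{eq:past}
\partial_t^4\Sigma_j^-\le-L^{-C\eta}(a_j^-)^2 .
\end{equation}
For $x\in X$, using the functions built from $x$, define
$$F_0(x)=\Sigma_n(x)-\Sigma_n^-(x),\qquad F_1(x)=\dot\Sigma_n(x)-\dot\Sigma_n^-(x).$$
At $x$ we have $|d\xi_n(e_n)|\le1/a_n$ and $|\dot\xi_n|\ge a_n/4$. So $-\Sigma_n(x)$ differs from the slope $dt/ds$ of $e_n$ by at most $8a_n^{-2}$. The same holds for the past, and therefore $|F_0|\le CL^{-n}$ on $X$. We show next that $F_1$ is also small on most of $X$.

\begin{lemma}\label{lem:first}
The set $X'=\{x\in X:|F_1(x)|\le L^{-n/5}\}$ satisfies $|X\setminus X'|\le CL^{-n/4}$.
\end{lemma}

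\begin{proof}
Let $x,y\in X$ be at a distance $d\in[L^{-n/2},L^{-n/4}]$. For both points $\rho_l\le2\varepsilon n$ and $|\log_La_l-l|\le\varepsilon n$. Let $i$ be the largest integer with $L^{-i}\ge L^{(2C_2+2)\varepsilon n}d$. Then $y$ lies in the discs $\frac12\DD_l$ of $x$ for all $l\le i$. By \eqref{eq:crude}, the functions built from $x$ satisfy $|\ddot\Sigma_i|\le L^{C\varepsilon n}$ between $x$ and $y$, and
$$|\Sigma_n-\Sigma_i|(x)\le L^{C\varepsilon n}d^2,\qquad|\dot\Sigma_n-\dot\Sigma_i|(x)\le L^{C\varepsilon n}d .$$
Here $C$ does not depend on $\varepsilon$. The first of these bounds also holds at $y$ for the functions built from $y$. The two versions of $\Sigma_i$ use the same branches, though possibly different $\xi_i$. By \eqref{eq:bracket} they differ at $y$ by at most $L^{C\varepsilon n}d^2$. Taylor's formula, for the future and for the past, gives
$$|F_0(y)-F_0(x)-F_1(x)(y-x)|\le L^{C\varepsilon n}d^2 .$$
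Hence $|F_1(x)|\le CL^{-n/2}+L^{C\varepsilon n-n/4}$, so $x\in X'$. Thus $X\setminus X'$ meets every interval of length $L^{-n/4}$ in a set of diameter at most $L^{-n/2}$.
\end{proof}

The matching of scales in the next proof is adapted from \cite{openai}.

\begin{lemma}\label{lem:porous}
$|X'|\le L^{-cn}$.
\end{lemma}

\begin{proof}
For $x\in X'$, call $(j,j')$ a {\em matched pair} if $j\in[n/20,n/10]$ is regular in $[0,n]$, $-j'$ is regular in $[-n,0]$, and $|g(0,j)-g(0,-j')|\le3/5$. Then $j'\in[10,n-10]$.

At least $n/40$ values of $j$ are matched. To see this, note that each $g(0,j)$ lies in some step $[g(0,-l),g(0,-l-1))$. If $-l$ and $-l-1$ are both regular, the step has length at most $1+\eta$, and one of its ends gives a match. By \eqref{eq:pliss}, the number and the total length of the other steps are at most $C\varepsilon n/\eta$. By \eqref{eq:rate}, the values $g(0,j)$ at regular times are $9/10$ apart. So at most $C\varepsilon n/\eta$ values of $j$ are irregular or unmatched.

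For each matched $j$ choose one $j'$, and put
$$a=\max(a_j,a^-_{j'}),\qquad k=\lceil100\log_La\rceil+1,\qquad h_k=L^{-k/100}.$$
Different $j$ give values of $k$ more than $10$ apart. Divide $X'$ into at most $C^n$ classes, according to the regular times of the future, those of the past, and the set of values of $k$.

Fix a class and one of its values $k$. Let $U$ be an interval of length $h_k$ containing a point $x$ of the class, and let $(j,j')$ be the corresponding pair of $x$. Then $U\subset\frac12\DD_j\cap\frac12\DD^-_{j'}$. Let $F=\Sigma_j-\Sigma^-_{j'}$ be built from $x$. By Lemma~\ref{lem:fourth} and \eqref{eq:past}, the two fourth derivatives add up:
$$\partial_t^4F\ge L^{-C\eta}a^2\quad\text{on }U.$$
Let $y\in U$ be in the same class. It follows the branches of $x$ from time $-j'$ to time $j$, and its $a_j$ and $a^-_{j'}$ are within a factor $2$ of those of $x$. These two times are regular for $y$, so $y$ yields the same function $F$. The second estimate of Lemma~\ref{lem:fourth} at $y$ gives
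$$|\dot F(y)|\le|F_1(y)|+O^*(L^{-2/5}/a)=O^*(L^{-2/5}/a).$$
Since its third derivative is positive, $\dot F$ has at most three intervals of monotonicity in $U$. So the last inequality defines at most three intervals. Taking a third finite difference of $\dot F$, we see that each has length $O^*(L^{-2/15}/a)\le L^{-1/10}h_k$.

Apply this successively to the values of $k$, in increasing order, each time covering the intervals obtained by intervals of the next length $h_k$. Each step multiplies the total length of the cover by at most $6L^{-1/10}$. Thus $|X'|\le C^n(6L^{-1/10})^{n/40}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tang}]
The last two lemmas and Fubini's theorem give $\mu(\mathcal X_n)\le L^{-cn}$ for large $n$. Put $\alpha=\varepsilon\eta/100$. Take a point of $\mathcal B_n$ and shift time so that the junction is at $0$. We get $i\le0\le j$ with $D[i,0],D[0,j]\le10\alpha n$ and $\Gamma(i,j)\ge\eta n/2$. Since $\Gamma(i,j)\le2\min(g(i,0),g(0,j))$, both $|i|$ and $j$ are at least $l=\lfloor\eta n/5\rfloor$. Also $10\alpha n\le\varepsilon l$. By \eqref{eq:angle} and \eqref{eq:converge},
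$$|e_{-l}\wedge e_l|\le L^{-\eta n/2}+4L^{-2l+2\varepsilon l}\le L^{-l}.$$
So the shifted point is in $\mathcal X_l$, and $\mu(\mathcal B_n)\le(n+1)\mu(\mathcal X_l)$.
\end{proof}

\section{Tubes around Stable Curves}\label{sec:tubes}

We now show that an orbit with a regular past is likely to have a very good future, even when this past has a noticeable defect. Put $\tau=\alpha/10$. We increase the absolute constant $n_0$ when needed. Define
\begin{align*}
\mathcal H_n&=\{x:\ D[0,k]>\tau k/4\text{ for some }k\le n\},\\
\mathcal P_n&=\{x:\ \text{for some }l\le n,\ 0\text{ is regular in }[-l,0]\text{ and }D[-l,0]\ge3\tau n\},\\
\mathcal T_n&=\{x:\ D[-n,0]\ge2\tau n,\ D[0,n]\le\tau n\}.
\end{align*}

\begin{theorem}\label{thm:bridge}
For every moderate $\kappa$ there is a moderate $\epsilon$ such that, if $n\ge n_0$ and $\mu(\mathcal H_n)\le\epsilon$, then
$$\mu\big(\mathcal P_n\cap\{D[0,n]>\tau n\}\big)\le\kappa\,\mu(\mathcal T_n).$$
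\end{theorem}

\begin{definition}
A point $x$ is {\em $n$-regular} if $0$ is regular in $[0,n]$. The {\em tube} $Q(x,n,\sigma)$ is the path component of $x$ in the set of $y\in M$ with $m(y_k)=m(x_k)$ for $0\le k<n$ and
$$|\varphi(y)-\varphi(x)|\le\sigma,\qquad|b(y)-b(x)|\le\sigma,\qquad|y_k-x_k|\le\sigma L^{-k/4}\quad(1\le k\le n).$$
\end{definition}

The following is a version of the volume lemma of \cite{br}. We write $D_y$ for the defect along the orbit of $y$.

\begin{lemma}\label{lem:tube}
Let $x$ be $n$-regular, $n\ge1$, and let $0<\sigma\le\chi(x)^{2A}$. There are $h>0$ and a graph $\varphi=f(b)$ through $x$, defined for $|b-b(x)|\le3\sigma$ and with $|f'|\le L^{-1/7}$, such that the sets $\mathcal N(s,t)=\{|b-b(x)|\le s,\ |\varphi-f(b)|\le t\}$ satisfy
$$\mathcal N(\sigma,h/2)\subset Q(x,n,\sigma)\subset Q(x,n,3\sigma)\subset\mathcal N(3\sigma,4h).$$
For $y$ in these sets and $k\le n$, we have $|D_y[0,k]-D_x[0,k]|\le Ck/\log L$.
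\end{lemma}

\begin{proof}
Let $y\in Q^*=Q(x,n,10\sigma)$. Lemma~\ref{lem:flight}(b) applies to the first flight. As $\rho_k\le\eta(k+1)$, Lemma~\ref{lem:perturb} applies on $[1,n]$ with $\theta\le L^{-1/5}$. So the margins of $y$ are within a factor $2$ of those of $x$. In particular a path can leave $Q^*$ only by violating one of the defining inequalities.

Put $V_k=\Lambda(x)\,\Pi_{1k}\,u(x_1)$. By Lemmas~\ref{lem:flight} and~\ref{lem:perturb}, $DG^k(y)v$ differs from $d\varphi_y(v)V_k$ by at most $L^{4/5+C\eta}\|\Pi_{1k}\|\,|v|$. By Lemma~\ref{lem:add}, $\|\Pi_{0k}\|\ge L^{1-C\eta}\|\Pi_{1k}\|$. Taking $y=x$ we get $|V_k|\ge L^{1-C\eta}\|\Pi_{1k}\|$. Hence, on $Q^*$,
\begin{equation}\label{eq:rankone}
|DG^k(y)v-d\varphi_y(v)V_k|\le L^{-1/6}|V_k|\,|v|\qquad(1\le k\le n).
\end{equation}
So $\|DG^k(y)\|$ is within a factor $3$ of $\|\Pi_{0k}\|$, and the bound on the defects follows. In particular $D_y[0,k]\le2\eta k$.

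Consider the smooth line field $e=e(DG^n(y))$ on $Q^*$. By \eqref{eq:rankone}, $|d\varphi(e)|\le2L^{-1/6}$, and so $|db(e)|\ge L^{-\eta}$. By \eqref{eq:svd} and \eqref{eq:converge}, $|DG^k(y)e|\le L^{-k/2}$ for $1\le k\le n$. The integral curve through $x$ is therefore a graph $\varphi=f(b)$ with $|f'|\le L^{-1/7}$. Along it, $|y_k-x_k|\le3\sigma L^{\eta-k/2}=o(1)\,\sigma L^{-k/4}$ while $|b-b(x)|\le3\sigma$. So it stays in $Q^*$ over this whole interval.

Let $h=\min_{1\le k\le n}\sigma L^{-k/4}/|V_k|$. Move a point of the graph by $t\,\partial_\omega$, with $|t|\le4h$. By \eqref{eq:rankone}, its $k$-th image moves by a distance $(1+o(1))|t|\,|V_k|$. Thus $\mathcal N(3\sigma,4h)\subset Q^*$ and $\mathcal N(\sigma,h/2)\subset Q(x,n,\sigma)$. Moreover, the two sides $|\varphi-f(b)|=4h$ do not meet $Q(x,n,3\sigma)$. This set is path connected, so it lies between them.
\end{proof}

If $Q(x,n,\sigma)$ meets $Q(x',n',\sigma)$ and $n\le n'$, the triangle inequality gives $Q(x',n',\sigma)\subset Q(x,n,3\sigma)$. Given any family of tubes as in Lemma~\ref{lem:tube} with the same $\sigma$, we select disjoint ones greedily, in increasing order of $n$. We obtain a countable disjoint subfamily whose sets $\mathcal N(3\sigma,4h)$ cover all the centers. We call it a {\em Vitali subfamily}.

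\begin{lemma}\label{lem:typical}
Given moderate $\kappa$ and $\sigma_0$, there are moderate $\epsilon$ and $\sigma_1$ such that, if $N\le\infty$ and $\mu(\mathcal H_N)\le\epsilon$, the following hold.
\begin{enumerate}
\item[(a)] On every unstable curve of length at least $\sigma_0$, all points but a proportion $\kappa$ satisfy $\chi\ge\sigma_1$ and $D[0,k]\le\tau k/2$ for all $k\le N$.
\item[(b)] On every long unstable curve, all points but a proportion $\kappa$ satisfy $D[0,k]\le\tau k$ for $n_0\le k\le N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\gamma$ be the curve and $k_0=\lceil3/\eta\rceil$. Apply Lemma~\ref{lem:growth}(a) $k_0$ times, with losses small enough to compensate for the distortion. Outside a proportion $\kappa/2$ of $\gamma$, the first $k_0$ flights have margins at least some moderate $\sigma_1$. At these points $D[0,k]\le\tau k/2$ for $k\le k_0$, by Lemma~\ref{lem:carried}.

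Let $Y$ be the set of those among them at which $D[0,k]>\tau k/2$ for some $k\le N$. For $x\in Y$ let $k>k_0$ be the first such time, and put $\sigma=\sigma_1^{2A}$. We attach to $x$ a tube contained in $\mathcal H_N$.

If $w_{k-1}\le\eta k/10$, then $x$ is $k$-regular by \eqref{eq:extend}. By Lemma~\ref{lem:tube}, $Q(x,k,\sigma)\subset\mathcal H_N$.

If $w_{k-1}>\eta k/10$, take $Q(x,k-1,\sigma)$. Each of its points $y$ has $w(y_{k-1})>\eta k/20$. For otherwise, since $|y_{k-1}-x_{k-1}|\le L^{-(k-1)/4}$, Lemma~\ref{lem:flight}(c) at $y_{k-1}$ would give $w_{k-1}\le\eta k/10$. So $D_y[0,k]>\eta k/40\ge\tau k/4$, and again the tube lies in $\mathcal H_N$.

Take a Vitali subfamily, with widths $h_i$. Disjointness gives $\sum2\sigma h_i\le4\pi\epsilon$. The curve $\gamma$ meets each set $\mathcal N(3\sigma,4h_i)$ in a length at most $Ch_i$, because $\varphi-f(b)$ has derivative at least $1/2$ along $\gamma$. Thus $|Y|\le C\epsilon/\sigma$. This is less than $\kappa\sigma_0/2$ for a suitable moderate $\epsilon$.

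(b) Apply Lemma~\ref{lem:growth}(a) once, and then (a), with smaller constants, to the images of the arcs. On these arcs $\chi\ge r$, so $w\le A$. By \eqref{eq:extend}, the points obtained satisfy $D[0,k]\le D[1,k]+2+2A\le\tau k$ for $n_0\le k\le N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bridge}]
Put $\sigma=L^{-2\eta}$. Let $x\in\mathcal P_n$, with $l$ as in the definition. Then $\mathcal Ix$ is $l$-regular, and so $\sigma\le\chi(\mathcal Ix)^{2A}$. Take a Vitali subfamily of the tubes $Q(\mathcal Ix,l,\sigma)$. Let $N_i\subset N_i^*$ be the images under $\mathcal I$ of the corresponding sets $\mathcal N(\sigma,h/2)$ and $\mathcal N(3\sigma,4h)$. The $N_i$ are disjoint, the $N_i^*$ cover $\mathcal P_n$, and $\mu(N_i^*)=24\mu(N_i)$. By Lemma~\ref{lem:tube}, $D[-n,0]\ge2\tau n$ on $N_i$.

Each $N_i^*$ is foliated by the curves $\omega-\beta=f(-b)+\mathrm{const}$. These are long unstable curves, and $d\varphi/db$ varies on each of them by a factor less than $2$. Apply Lemma~\ref{lem:typical}(b) with a small moderate $\kappa'$. By Fubini's theorem,
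$$\mu(N_i^*\cap\{D[0,n]>\tau n\})\le48\kappa'\mu(N_i).$$
If $\kappa'\le1/96$, this also gives $\mu(N_i\cap\mathcal T_n)\ge\mu(N_i)/2$. Summing over $i$ proves the theorem with $\kappa=96\kappa'$.
\end{proof}

\section{Measure of the Chaotic Region}\label{sec:measure}

In this section we prove Theorem~\ref{thmA} by bounding, uniformly in $N$, the measure of
$$\mathcal S_N=\{x:\ D(J)>\eta|J|\text{ for some }J\ni0\text{ with }|J|\le N\}.$$
Here $N$ is a power of $2$. Constants may depend on $\eta$, $\alpha$ and $n_0$, but not on the number $\kappa$ of Theorem~\ref{thm:bridge}. We use the maximal ergodic inequality in the following form: if $f\ge0$, the points $x$ for which the average of $f(x_k)$ over some interval containing $0$ exceeds $t$ have measure at most $2t^{-1}\int f\,d\mu$.

Let $w^*=w\cdot1_{\{w>\tau/100\}}$. By Lemma~\ref{lem:tail} and Theorem~\ref{thm:tang}, there is an absolute $c_1>0$ with
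$$\int w^*\,d\mu\le r^{c_1},\qquad\sum_{n\ge n_0}(n+1)\mu(\mathcal B_n)\le r^{c_1}.$$
Let $\mathcal E$ be the set of $x$ for which at least one of the following happens:
\begin{itemize}
\item $w_k>\tau/100$ for some $-n_0\le k<n_0$;
\item $W(J)>\tau|J|/50$ for some $J\ni0$;
\item $x_i\in\mathcal B_{j-i}$ for some $[i,j]\ni0$ with $j-i\ge n_0$.
\end{itemize}
Then $\mu(\mathcal E)\le Cr^{c_1}$ and $\mathcal I\mathcal E=\mathcal E$. Outside $\mathcal E$, Lemma~\ref{lem:carried} gives $D(J)\le\tau|J|/50$ for all $J\ni0$ with $|J|\le n_0$.

Put $s_N=\mu(\mathcal S_N)+r^{c_1}$ and $f_N=2w^*+4\cdot1_{\mathcal S_N}$. By Lemma~\ref{lem:carried},
\begin{equation}\label{eq:dominate}
D(I)\le\frac{\tau|I|}{50}+\sum_{k\in I}f_N(x_k)\quad\text{for }|I|\le N,\qquad\int f_N\,d\mu\le4s_N .
\end{equation}

\begin{lemma}\label{lem:three}
We have
$$\mu(\mathcal H_N)\le Cs_N,\qquad s_{2N}\le Cs_N,\qquad\sum_{n=2^k\le N}\mu(\mathcal T_n)\le Cs_N .$$
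\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:dominate} and the maximal inequality.

Let $x\in\mathcal S_{2N}\setminus(\mathcal S_N\cup\mathcal E)$, and let $J$ be an interval as in the definition of $\mathcal S_{2N}$. Then $|J|>\max(N,n_0)$. Split $J$ into two parts of length at most $N$. As $x\notin\mathcal E$, one of them has defect larger than $10\alpha|J|$. By \eqref{eq:dominate}, $\sum_{|k|\le2N}f_N(x_k)\ge\alpha N$. Markov's inequality gives the second bound.

For the third, let $\widetilde D(I)$ be the maximum of $\sum_l(D(J_l)-\tau|J_l|/2)$ over all families, possibly empty, of nondegenerate subintervals of $I$ with disjoint interiors. It is nonnegative and superadditive, and $D(I)-\tau|I|/2\le\widetilde D(I)\le D(I)$. Put $Y_n=\widetilde D[0,n]/n$ and $Y_n^-=\widetilde D[-n,0]/n$. Superadditivity and the invariance of $\mu$ give
$$\int\big(e^{-Y_n}-e^{-Y_{2n}}\big)\,d\mu\ge\frac12\int\big(e^{-Y_n/2}-e^{-Y_n^-/2}\big)^2d\mu\ge c\,\mu(\mathcal T_n),$$
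since $Y_n\le\tau$ and $Y^-_n\ge3\tau/2$ on $\mathcal T_n$. The left sides telescope, and their sum is at most $\int Y_{2N}\,d\mu$. By \eqref{eq:dominate}, $\widetilde D[0,2N]\le2\sum_{k=0}^{2N}f_{2N}(x_k)$. So this integral is at most $Cs_{2N}\le Cs_N$.
\end{proof}

We now consider the points which see a defect on both sides at the same scale:
$$\mathcal V_N=\{x:\ D[-n,0]>\alpha n\text{ and }D[0,n]>\alpha n\text{ for some }n=2^k\le N\}.$$

\begin{lemma}\label{lem:SV}
$\mu(\mathcal S_N)\le Cr^{c_1}+C\mu(\mathcal V_N)$.
\end{lemma}

\begin{proof}
Let $x\in\mathcal S_N\setminus\mathcal E$. There is $J=[i,j]\ni0$ with $n_0<n=|J|\le N$ and $D(J)>\eta n$. Put
$$t_1=\max\{t\in J:D[i,t]\le2\alpha n\},\qquad t_2=\min\{t\in J:D[t,j]\le2\alpha n\}.$$
If $t_2-t_1\le2\alpha n$, then \eqref{eq:extend} and $W(J)\le\alpha n$ give $D[t_1,j]\le10\alpha n$. This means $x_i\in\mathcal B_n$, which is excluded. So at least $\alpha n$ times $t$ satisfy $t_1<t<t_2$. Let $n'\le N$ be the power of $2$ in $[n,2n)$. For these times, $D[t-n',t]$ and $D[t,t+n']$ both exceed $2\alpha n>\alpha n'$, so $x_t\in\mathcal V_N$. The maximal inequality for $1_{\mathcal V_N}$ concludes the proof.
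\end{proof}

\begin{lemma}\label{lem:VP}
$\displaystyle\mu(\mathcal V_N)\le Cr^{c_1}+6\sum_{n_0<n=2^k\le2N}\mu\big(\mathcal P_n\cap\{D[0,n]>\tau n\}\big)$.
\end{lemma}

\begin{proof}
Let $x\in\mathcal V_N\setminus\mathcal E$, and let $n$ be the least scale as in the definition of $\mathcal V_N$. Then $n>n_0$, and one of $D[0,n/2]$, $D[-n/2,0]$ is at most $\alpha n/2$. By reversibility, at the cost of a factor $2$ in measure, we may assume it is the first.

Since $x\notin\mathcal E$, \eqref{eq:extend} shows that adding one flight inside $[-n,n]$ increases a defect by at most $\alpha n/10$. Let $j$ be the first time with $D[0,j]>\alpha n$, and let $i<0$ be the last time with $D[i,j]>2\alpha n$. Using superadditivity for the bound on $i$, we have
$$n/2<j\le n,\qquad i\ge-n,\qquad D[0,j]\le1.1\,\alpha n,\qquad D[i,j]\le2.1\,\alpha n .$$
By \eqref{eq:pliss}, at least $n/4$ times $k\in[0,n/2]$ are regular in $[i,j]$. For each of them Lemma~\ref{lem:add} gives
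\begin{align*}
D[k,j]&\ge D[0,j]-D[0,k]-1\ge0.5\,\alpha n-1>2\tau n,\\
D[i,k]&\ge D[i,j]-D[k,j]-1\ge0.9\,\alpha n-1\ge6\tau n .
\end{align*}
So $x_k\in\mathcal P_{2n}\cap\{D[0,2n]>2\tau n\}$. By the invariance of $\mu$, the points $x$ considered at the scale $n$ have measure at most three times that of this set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Combine the three lemmas with Theorem~\ref{thm:bridge}. There is an absolute $C_3$, independent of $\kappa$, such that $s_1\le C_3r^{c_1}$ and
$$s_N\le C_3r^{c_1}+C_3\kappa\,s_N\qquad\text{whenever }\mu(\mathcal H_{2N})\le\epsilon .$$
Fix $\kappa=1/(2C_3)$, and with it the moderate number $\epsilon$. Suppose that $s_{N/2}\le2C_3r^{c_1}$. By Lemma~\ref{lem:three}, $\mu(\mathcal H_{2N})\le Cr^{c_1}\le\epsilon$, and so $s_N\le2C_3r^{c_1}$. By induction this holds for all $N$. Therefore $\mu(\mathcal H_\infty)\le Cr^{c_1}$, and the set
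$$\mathcal R=\{x:\ D(J)\le\eta|J|\text{ for all }J\ni0\}$$
has measure at least $1-r^{c}$, with $c=c_1/2$. On $\mathcal R$ we have $g(0,n)\ge(1-\eta)n$, so $\lambda\ge\log(1/r)$.

By Lemma~\ref{lem:carried},
$$n-W[0,n]-4\sum_{k=0}^n1_{M\setminus\mathcal R}(x_k)\le g(0,n)\le n+\tfrac12W[0,n].$$
Integrate, divide by $n$ and let $n\to\infty$. With Lemma~\ref{lem:tail} we get
$$\Big|\int\lambda\,d\mu-\log L\Big|\le2A\int\log\frac1\chi\,d\mu+4r^c\log L\le C\log\frac1{\bd}.$$
The estimate of $h_\mu(G)$ follows from (P1). By Abramov's formula, the billiard map also has positive entropy.
\end{proof}

\section{Ergodicity and Coexistence with Elliptical Islands}\label{sec:erg}

We prove that $\mathcal R$ lies in a single ergodic component by Hopf's argument. The connection between different unstable curves is provided by a trajectory of period two.

\begin{lemma}\label{lem:reach}
Every long unstable curve contains an arc which is mapped by $G^3$ onto a full unstable curve with $\psi=\pi+o(1)$.
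\end{lemma}

\begin{proof}
Lemma~\ref{lem:growth}(b) gives a full curve after one step. On a full curve, $\varphi=\psi-\pi+2\beta$ covers the whole circle, except possibly for an $o(1)$-neighborhood of $\psi$. So we can apply Lemma~\ref{lem:growth}(b) again, to a long subarc where $|\sin\varphi|\ge1/2$. Since $\sin\psi'=\sin\varphi+o(1)$, we get a full curve with $|\sin\psi|\ge2/5$. It contains an arc on which $\varphi$ runs over $[-r^{1/2},r^{1/2}]$.

On that arc \eqref{eq:flight} gives $\psi^{(1)}=\pi+o(1)$, $|\dot\psi^{(1)}|\le2$ and $r\dot b^{(1)}=2\bd+o(1)$. Also $|b^{(1)}|\le4$ at $\varphi=0$. Hence $b^{(1)}$ runs over $[-1,1]$ on a subarc. There $m=1$, and the image of this subarc is the required curve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Suppose that $z$ is $n$-regular for every $n$, and let $\sigma\le\chi(z)^{2A}$. A subsequence of the graphs of Lemma~\ref{lem:tube} converges to an $L^{-1/7}$-Lipschitz graph $\gamma^s(z)$ over $|b-b(z)|\le\sigma$. All its points follow the branches of $z$, and their orbits approach that of $z$ exponentially fast. So, when $z$ is typical for Pesin theory, $\gamma^s(z)$ lies in its stable manifold. In the same way, taking $\sigma=L^{-2\eta}$, the unstable manifold of almost every $x\in\mathcal R$ contains the long unstable curve $\gamma^u(x)=\mathcal I\gamma^s(\mathcal Ix)$.

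Fix $q\ge1$ and a continuous function $f$ on $\overline M$. Let $f^+$ and $f^-$ be its forward and backward Birkhoff averages under $G^q$. They agree almost everywhere, and $f^-$ is constant on $\gamma^u(x)$. By (P2), for almost every $x\in\mathcal R$, almost every point of $\gamma^u(x)$ is typical and has $f^+=f^-(x)$.

Take two such points $x$ and $\tilde x$. Let $\gamma$ and $\tilde\gamma$ be the full curves obtained from $\gamma^u(x)$ and $\gamma^u(\tilde x)$ by Lemma~\ref{lem:reach}. On both of them $\varphi=2\arcsin b+o(1)$. Apply Lemma~\ref{lem:typical}(a) to $\gamma$, with $\kappa=1/2$ and $N=\infty$. Half of the points $z\in\gamma$ have a curve $\gamma^s(z)$ of some moderate size $\sigma$. All these curves cross $\tilde\gamma$ transversally. The function $f^+\circ G^{-3}$ is constant along them. It equals $f^-(x)$ almost everywhere on $\gamma$, and $f^-(\tilde x)$ almost everywhere on $\tilde\gamma$. By (P2), $f^-(x)=f^-(\tilde x)$.

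The functions $f^-$ are dense among the $G^q$-invariant functions in $L^2(\mu)$. So every such function is almost everywhere constant on $\mathcal R$. With $q=1$, this shows that $G$ is ergodic on $\mathcal C=\bigcup_nG^n\mathcal R$. The ergodic components of $G^q$ in $\mathcal C$ have equal measures. One of them contains $\mathcal R$, and $\mu(\mathcal R)>1/2$, so there is only one. By (P3), $G$ is Bernoulli on $\mathcal C$.

It remains to measure the chords $(\varphi,p)$ with $|p|\le\delta+r$ which do not lead to $\mathcal C$. Those with $|p|>\delta$ have area $4\pi r$. If $|p|\le\delta$, the directions which meet the obstacle contain an arc of length $2r$. By \eqref{eq:dirichlet}, the chords which miss the obstacle during $N$ reflections have area at most $C/(rN)$. Those which reach $M\setminus\mathcal C$ within $N$ reflections have area at most $CrN\mu(M\setminus\mathcal C)$. With $N=\lfloor r^{-1-c/2}\rfloor$ the total is at most $Cr^{c/2}$, out of an area $4\pi(\delta+r)$. Decreasing $c$ completes the proof.
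\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
It is shown in \cite[Theorem~3 and its proof in Section~6]{bdk} that, for each rational $\kappa\in(1/4,1/2)$, the point $(\sin\kappa\pi,0)$ is a limit of parameters for which $G$ has a generic elliptic periodic point. Those close enough to the limit lie in the interior of $\Omega_B$. A generic elliptic point has no low order resonance and a nonzero first Birkhoff coefficient, so it persists for an open set of parameters. By KAM theory it is surrounded by a set of invariant curves of positive measure, on which $\lambda=0$. Theorems~\ref{thmA} and~\ref{thmB} apply to all these parameters, and the numbers $\sin\kappa\pi$ are dense in $[1/\sqrt2,1]$.
\end{proof}

\end{document}
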